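\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\ztr}{0-tr}
\newcommand{\gcl}{\gamma_{\mathrm{cl}}}
\newcommand{\bess}{\beta_{\mathrm{ess}}}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathbb E}
\newcommand{\Mt}{\widetilde M}
\newcommand{\CIc}{C^\infty_{\mathrm c}}
\newcommand{\indic}{\mathbf 1}

\title[The gap of almost every metric]{The essential spectral gap of almost every\\ convex co-compact metric}
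\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the essential spectral gap of almost every negatively curved,
compactly supported perturbation of a convex co-compact hyperbolic metric,
in every dimension. The gap equals half the classical escape rate, and
infinitely many resonances approach the corresponding line.
This gives an almost sure version of both halves of the Jakobson--Naud
conjecture, and of Zworski's conjecture for these manifolds, with no
pressure or pinching condition. The main step is square root cancellation in sums
over geodesics whose length is an arbitrarily large multiple of the
Ehrenfest time.
\end{abstract}

\maketitle

\section{Introduction}

We study scattering resonances of negatively curved manifolds of infinite volume.
Let $(M,g_0)=\Gamma\backslash\mathbb H^d$, $d\geq 2$, be a noncompact orientable
convex co-compact hyperbolic manifold, with $\Gamma$ non-elementary.
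Fix a proper smooth function $r:M\to[0,\infty)$ whose Hessian is positive definite
on $\{r\geq1\}$, and put $\K_a:=\{r\leq a\}$. (One can take a small multiple of the reciprocal
of a boundary defining function, so $\K_1$ can be as large as we wish.)
Let $\mathcal G$ be the set of smooth metrics on $M$ which have negative sectional curvature and
equal $g_0$ on $\{r\geq 1\}$.

For $g\in\mathcal G$, put
$$
P_g:=-\Delta_g-\tfrac{(d-1)^2}{4},\qquad
R_g(\lambda):=(P_g-\lambda^2)^{-1},\quad \Im\lambda\gg1 .
$$
The family $R_g(\lambda):L^2_{\mathrm{comp}}\to L^2_{\mathrm{loc}}$ continues meromorphically
to $\mathbb C$~\cite{MM,GZ95} and its poles are the \emph{resonances}.
The \emph{essential spectral gap} is
$$
\bess(g):=\sup\{\beta\colon \text{there are finitely many resonances with }\Im\lambda>-\beta\}.
$$
It governs the decay of high frequency waves. The decay of classical particles under the
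geodesic flow $\Phi_s$ on $SM$ is governed by the \emph{escape rate}
\begin{equation}
\label{e:escape}
\gcl(g):=-\lim_{t\to\infty}\frac1t\log\vol\{v\in SM\colon
\Phi_s(v)\text{ lies over }\K_3\text{ for all }s\in[0,t]\}.
\end{equation}
By Bowen--Ruelle~\cite{BR} the limit exists and $\gcl=-\mathcal P(1)>0$, where $\mathcal P(a)$ is the
topological pressure of $-a$ times the unstable Jacobian on the trapped set. For the hyperbolic metric,
$\gcl=d-1-\delta$ where $\delta$ is the dimension of the limit set.

Zworski~\cite[Conjecture~3]{Zw} conjectured that hyperbolic trapping always produces a gap.
Jakobson--Naud~\cite{JN} conjectured that for hyperbolic surfaces $\bess=\frac{1-\delta}2$, that is
\begin{equation}
\label{e:JN}
\bess(g)=\tfrac12\gcl(g).
\end{equation}
We prove~\eqref{e:JN} for almost every $g\in\mathcal G$.

\subsection{Random metrics and statement of the result}

Fix a smooth metric $g_*$ equal to $g_0$ on $\{r\geq1\}$, and
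$\vartheta\in C^\infty(M)$ which is positive on $\{r<1\}$ and zero elsewhere.
Embed a neighborhood of $\K_1$ in a closed connected $d$-dimensional Riemannian manifold $\widehat M$, and let
$(e_j)$ be a real orthonormal basis of $L^2(\widehat M)$ with $-\Delta e_j=\nu_j^2e_j$.
Fix numbers $c_j$ such that
\begin{equation}
\label{e:cj}
\exp\big(-C_a(1+\nu_j)^a\big)\leq c_j\leq C_N(1+\nu_j)^{-N}\quad\text{for all }a>0,\ N;
\end{equation}
an example is $c_j=\exp(-\log^2(2+\nu_j))$. For a sequence $\omega=(\omega_j)$ of independent
standard Gaussians, define
\begin{equation}
\label{e:random}
\varphi_\omega:=\vartheta\sum_j c_j\omega_je_j,\qquad g_\omega:=e^{2\varphi_\omega}g_*.
\end{equation}
Almost surely $\varphi_\omega$ is smooth. If $g_*\in\mathcal G$, then $g_\omega\in\mathcal G$ with positive probability.

\begin{theorem}
\label{t:main}
For almost every $\omega$ such that $g:=g_\omega$ is negatively curved, the identity~\eqref{e:JN} holds.
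More precisely, for each $\varepsilon>0$:
\begin{enumerate}
\item for each $\chi\in\CIc(M)$ there exist $C,N$ such that the region
$$
|\Re\lambda|\geq C,\qquad -\tfrac12\gcl(g)+\varepsilon\leq\Im\lambda\leq1
$$
contains no resonances, and $\|\chi R_g(\lambda)\chi\|_{L^2\to L^2}\leq|\lambda|^N$ there;
\item for all large $\Lambda$, there are at least $\Lambda^{1-\varepsilon}$ resonances with
$$
|\Re\lambda|\leq\Lambda,\qquad |\Im\lambda+\tfrac12\gcl(g)|\leq\varepsilon .
$$
\end{enumerate}
\end{theorem}

In~\S\ref{s:reduction} we deduce Theorem~\ref{t:main} from two estimates for
small random perturbations of a fixed metric, Propositions~\ref{p:upper} and~\ref{p:lower}.
These are proved in~\S\ref{s:random}, using the geometric tools of~\S\ref{s:geometry}.

Some comments on the statement:
\begin{itemize}
\item The metric is sampled once, is smooth, and does not depend on the frequency.
\item Multiplying all $c_j$ by a small constant, we see that the metrics satisfying~\eqref{e:JN}
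are dense in $\mathcal G$ in the $C^\infty$ topology.
\item The theorem says nothing about a prescribed metric such as $g_0$. Nor does it cover finite dimensional
families, since the lower bound in~\eqref{e:cj} is essential to the proof.
\item The count in part~(2) is smaller than the one predicted by the fractal Weyl law for a wide strip.
We do not address that law.
\end{itemize}

\subsection{Earlier work and sources of the ideas}

The pressure bound $\bess\geq-\mathcal P(\frac12)$ is due to Patterson and Sullivan for hyperbolic manifolds;
see Nonnenmacher--Zworski~\cite{NZ} for general hyperbolic trapping. It gives no gap for thick trapped sets.
Naud~\cite{Naud} improved it for hyperbolic surfaces. Dyatlov--Zahl~\cite{DZa} reduced the problem to a
fractal uncertainty principle, which led to a positive gap for all convex co-compact hyperbolic surfaces
(Bourgain--Dyatlov~\cite{BD}), for surfaces of variable negative curvature (Tao~\cite{Tao}),
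and for some hyperbolic manifolds of higher dimension (see~\cite{Cohen,JZZ}).
In the opposite direction, \cite{JN} shows that $\bess\leq\frac{1-\delta}{2}+\delta^2$ for hyperbolic surfaces.
For random covers, sharp results at bounded frequency are proved in~\cite{CMN}.

Our starting point is the work of Cohen--Dyatlov~\cite{CDa,CDb}. They use the nonlinearity of the phase
to exclude the arithmetic progressions which obstruct uncertainty principles, and obtain an explicit gap for
hyperbolic surfaces with $\delta$ near $\frac12$. At frequency $h^{-1}$, uncertainty principles describe propagation for times
up to a fixed multiple of $\log(1/h)$, so every lost power of $h$ reduces the gap.
We use randomness in place of nonlinearity, and propagate for time $t=L\log(1/h)$ with $L$ arbitrarily large.
A loss of $h^{-C}=e^{Ct/L}$ is then harmless, and crude moment estimates give the sharp answer.

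The underlying heuristic is Berry's diagonal approximation~\cite{Berry}, used by Faure--Weich~\cite{FW}
to conjecture an analogue of~\eqref{e:JN} for transfer operators. The pairs of geodesics which obstruct it are
of the kind found by Sieber--Richter~\cite{SR}. Random perturbations were used to decorrelate the phases of
different trajectories by Gossart~\cite{Gossart}, Ingremeau--Vogel~\cite{IV}, and Moy~\cite{Moy1,Moy2}.
The model~\eqref{e:random} follows~\cite{CJW}, the parametrix on the universal cover follows B\'erard~\cite{Berard},
and the positive definite average over frequencies in~\S\ref{s:lower} is adapted from~\cite{JN}.

\section{Geodesics and waves on the universal cover}
\label{s:geometry}

In this section $g\in\mathcal G$ is fixed and all constants may depend on it.

\subsection{Notation and basic properties}
\label{s:notation}

Let $\Mt$ be the universal cover. It has bounded geometry, and curvature at most $-\kappa^2$ for some $\kappa>0$.
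Denote by $D(x,y)$ the distance on $\Mt$ and by $J(x,y)$ the density of the volume in polar coordinates centered at $y$, so that
\begin{equation}
\label{e:polar}
d\vol(x)=J(x,y)\,ds\,dv,\qquad x=\exp_y(sv),\quad v\in S_y\Mt .
\end{equation}
Fix a bounded Borel set $\mathcal F\subset\Mt$ which projects bijectively onto $\K_3$.
We will use the following standard facts.
\begin{itemize}
\item By continuity there is $r_0<1$ such that the Hessian of $r$ is positive definite on $\{r\geq r_0\}$.
Hence a geodesic segment with endpoints in $\K_3$ stays in $\K_3$, and stays in $\K_{r_0}$ except for two end pieces
of length at most a constant $C_1$. Closed geodesics lie in $\K_{r_0}$.
\item Nontrivial conjugacy classes $[\gamma]$ in $\Gamma$ correspond to oriented closed geodesics $\alpha$, iterates included.
Let $\ell_\alpha$ be the length and let $m_\alpha^{-2}$ be the absolute value of the determinant of the linearized
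Poincar\'e map on the unstable space. For every large enough $q$ we have~\cite[Chapters~4, 6, 7]{PPS}
\begin{equation}
\label{e:pressure}
\sum_{t\leq\ell_\alpha\leq t+q}m_\alpha^2=e^{-\gcl t+o(t)}\quad\text{as }t\to\infty.
\end{equation}
\item The mean curvature of a large sphere is exponentially close to that of the tangent horosphere. Therefore,
for $x$ on the axis of $\gamma$,
\begin{equation}
\label{e:J-m}
C^{-1}m_\alpha\leq J(\gamma x,x)^{-\frac12}\leq Cm_\alpha .
\end{equation}
\item The displacement function $f_\gamma(x):=D(\gamma x,x)$ is convex. If $z$ is the distance from $x$ to the axis,
comparison with curvature $-\kappa^2$ gives
$\sinh(\kappa f_\gamma/2)\geq\cosh(\kappa z)\sinh(\kappa\ell_\alpha/2)$.
Since $\ell_\alpha$ is bounded below, we get uniformly in $\gamma\neq1$
\begin{equation}
\label{e:displacement}
f_\gamma-\ell_\alpha\geq c\min(z,z^2),\qquad \partial_zf_\gamma\geq c\min(1,z),
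\end{equation}
where the second bound follows from the first by convexity.
\end{itemize}

\subsection{Tame functions}

For $\psi\in C^\infty(M;\mathbb R)$ supported in $\K_1$, put $g^\psi:=e^{2\psi}g$. We mark the objects
associated to $g^\psi$ with the superscript $\psi$. If $\psi$ is small in $C^2$, then $g^\psi\in\mathcal G$.

\begin{definition}
A function $F(\psi,x,y)$, $x,y\in\Mt$, is \emph{tame} if for each $k$ there exist $m,C$ such that
all derivatives of $F$ in $(\psi,x,y)$ of order at most $k$ are bounded by $C(1+D(x,y))^C$ when
$\|\psi\|_{C^m}\leq C^{-1}$. Derivatives in $x,y$ are covariant, and derivatives in $\psi$ are measured as multilinear forms on $C^m$.
\end{definition}

The point of this definition is that the bounds are polynomial in the distance, rather than exponential.

\begin{lemma}
\label{l:tame}
The function $(D^\psi)^2$ is tame. Moreover, let $x_\sigma$, $\sigma\in[0,1]$, be the $g^\psi$-geodesic with $x_0=y$, $x_1=x$.
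If $F$ is tame, then $F(\psi,x_\sigma,y)$ and its $\sigma$-derivative are tame, uniformly in $\sigma$.
\end{lemma}
\begin{proof}
Fix the point $(\psi,x,y)$ at which the derivatives are evaluated and put $S:=1+D(x,y)$.
Vary $x,y$ in normal coordinates, and vary $\psi$ in finitely many directions of $C^m$ norm at most~1.
Parametrize the resulting geodesics $\mathbf x(s)$ by $s\in[0,S]$, so that their speed is bounded.

Let $Y(s)$ be a covariant derivative of $\mathbf x(s)$ of order $k\geq1$ in these parameters, for the connection of the fixed metric $g^\psi$.
Differentiating the geodesic equation and commuting derivatives, we get
$$
Y''+\operatorname{Riem}(Y,\dot{\mathbf x})\dot{\mathbf x}=Z,\qquad |Y(0)|+|Y(S)|\leq C.
$$
Here $Z$ is a polynomial, with bounded coefficients, in $\dot{\mathbf x}$, the parameter derivatives of order less than $k$, and their $s$-derivatives.
Since the curvature is negative, $|Y|''\geq-|Z|$ in the sense of distributions. It follows that
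$$
\sup|Y|\leq C+S^2\sup|Z|,\qquad
\sup|Y'|\leq C\sup(|Y|+|Y''|)\leq C\sup(|Y|+|Z|).
$$
By induction on $k$, all $Y,Y'$ are bounded by powers of $S$. Both claims now follow from the chain rule, as
$x_\sigma=\mathbf x(\sigma S)$ and $(D^\psi)^2=S^2|\dot{\mathbf x}|_{g^\psi}^2$.
\end{proof}

In particular $D^\psi$ is tame on each set $\{D\geq s_0\}$, $s_0>0$. By the first variation formula,
\begin{equation}
\label{e:variation}
\partial_aD^{a\psi}(x,y)\big|_{a=0}=\int_{[y,x]}\psi\,ds,
\end{equation}
where $[y,x]$ is the $g$-geodesic segment.

\subsection{The wave kernel for long times}

Put $E(s):=\sin(s\sqrt P)/\sqrt P$, and for $\rho\in\CIc((0,\infty))$ define
$$
G_\rho(\mu):=\int\rho(s)e^{i\mu s}E(s)\,ds .
$$
By finite propagation speed, the kernel of this operator on $M$ is the sum over $\gamma\in\Gamma$ of its kernel on $\Mt$ evaluated at $(\gamma x,y)$.

\begin{lemma}
\label{l:kernel}
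Fix $N$ and $s_0>0$. Let $t,\mu\geq1$, let $\rho$ be supported in $[s_0,t]$ and lie in a bounded subset of $C^k(\mathbb R)$ for each $k$,
and let $\psi$ be small in $C^m$ for a large enough~$m$. Then the kernel of $G^\psi_\rho(\mu)$ on $\Mt$ is supported in $\{D^\psi\leq t\}$ and equals
\begin{equation}
\label{e:kernel}
\mu^{\frac{d-3}2}e^{i\mu D^\psi}(J^\psi)^{-\frac12}\sum_{j<N}\mu^{-j}b_j+\mathcal O(\mu^{d-N}e^{C_0t}).
\end{equation}
Here $C_0$ does not depend on $N$. We have $b_0=a_d\,\rho(D^\psi)$ for a constant $a_d\neq0$, and each $b_j$ is a finite sum of
terms $\rho^{(l)}(D^\psi)F$. The functions $F$ and $\log J^\psi$ are tame on $\{D\geq s_0/2\}$, and $J^\psi$ is bounded below there.
\end{lemma}
\begin{proof}
We drop the superscript $\psi$.

\noindent 1. Put $\Theta:=J/D^{d-1}$, so that $\Theta\geq1$. The function $H:=\frac12\Delta_xD^2-d$ is tame and vanishes on the diagonal. Since
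$\log\Theta=\int_0^1H(x_\sigma,y)\sigma^{-1}d\sigma$, Lemma~\ref{l:tame} shows that $\log\Theta$ is tame.
The Hadamard coefficients are given by
$$
u_0:=\Theta^{-\frac12},\qquad
u_k(x,y):=-u_0(x,y)\int_0^1\sigma^{k-1}(u_0^{-1}P_xu_{k-1})(x_\sigma,y)\,d\sigma .
$$
By Lemma~\ref{l:tame} and induction, each $u_k/u_0$ is tame.

\noindent 2. Let $E_k(s,D):=2^{-2k-1}\pi^{\frac{1-d}2}\chi_+^{k-\frac{d-1}2}(s^2-D^2)$ for $s>0$, where $\chi_+^a(x)=x_+^a/\Gamma(a+1)$.
The Hadamard construction~\cite[\S17.4]{H3}, which is global on $\Mt$ by~\cite{Berard}, gives
$$
E(s,x,y)=\sum_{k\leq N'}u_kE_k(s,D)+W,\qquad
W(s)=-\int_0^sE(s-s')\big[(Pu_{N'})E_{N'}(s',D)\big]\,ds'.
$$
For $N'$ large, the source term in brackets is $C^{N+2d}$ in $(s',x)$ and vanishes to high order at $s'=0$. It is supported in the ball $\{D\leq s'\}$,
which has volume $\mathcal O(e^{Cs'})$, and by Step~1 its derivatives are bounded by powers of $1+s'$.
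The operator $E(s)$ commutes with $P$ and has $L^2$ norm $\mathcal O(e^{ds})$. By elliptic regularity and Sobolev embedding,
$|\partial_s^lW|\leq C_Ne^{C_0s}$ for $l\leq N$. Integrating by parts $N$ times in $s$, we see that $W$ contributes to the remainder in~\eqref{e:kernel}.

\noindent 3. If $D\leq s_0/2$, then $E_k$ is smooth in $s$ on $\supp\rho$ and also contributes to the remainder. Otherwise we write
$\chi_+^a(s^2-D^2)=(s+D)^a\chi_+^a(s-D)$ and use the expansion
$$
\int\chi_+^a(s-D)f(s)e^{i\mu s}\,ds\sim e^{i\mu D}\sum_{l\geq0}c_{a,l}\,\mu^{-a-1-l}f^{(l)}(D),\qquad c_{a,0}\neq0,
$$
with $f(s)=\rho(s)(s+D)^a$. Its remainders are polynomially bounded in $t$. Since $u_0D^{-\frac{d-1}2}=J^{-\frac12}$, we get~\eqref{e:kernel}.
\end{proof}

\subsection{Counting geodesics near a given one}

The next lemma shows that subexponentially many geodesics of length $t$ stay within a negative power of $t$ from a given one.

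\begin{lemma}
\label{l:count}
For each $\varepsilon>0$ there exists $B\geq2$ such that the following holds for large $t$.
Let $\mathcal C\subset\K_3$ be the union of at most two geodesic segments of length $\leq2t$.
Consider the elements $\gamma\in\Gamma$ for which there exist $x,y\in\mathcal F$ such that
$D(\gamma x,y)\leq2t$, and each point of the projection of $[y,\gamma x]$ which lies in $\K_{r_0}$ is within distance $t^{-B}$ of $\mathcal C$.
Then the number of these $\gamma$ is at most $e^{\varepsilon t}$.
\end{lemma}
\begin{proof}
1. Fix $\iota\in(0,1)$ much smaller than the injectivity radius, and cut $\mathcal C$ into $k\leq Ct$ pieces of length at most $\iota$.
Let $\mathcal V\subset SM$ consist of the two unit tangent vectors at the midpoint of each piece.

Let $\mathbf x:[0,S]\to M$ be the projection of $[y,\gamma x]$, with unit speed, and let $C_1\leq s\leq S-C_1-1$.
Two of the $k+1$ points $\mathbf x(s+i\iota/k)$, $0\leq i\leq k$, are $t^{-B}$-close to the same piece. These points are at least $\iota/k$ apart,
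so the direction of $\mathbf x$ there is $\mathcal O(t^{1-B})$-close to a tangent direction of that piece. Hence $\dot{\mathbf x}(s)$ is
$\mathcal O(t^{1-B})$-close to $\Phi_{s'}(v)$ for some $v\in\mathcal V$, $|s'|\leq2$.

\noindent 2. Put $w:=8\varepsilon^{-1}\log t$. The map $\Phi_w$ on $S\Mt$ has Lipschitz constant at most $Ce^{Cw}$, and we choose $B$ so that $t^{1-B}e^{Cw}\leq1$.
Suppose that the points of $[y,\gamma x]$ at times $s$ and $s+w$ lie in $\gamma_1\mathcal F$ and $\gamma_2\mathcal F$.
By Step~1, $\gamma_1^{-1}\gamma_2\mathcal F$ is within bounded distance of the base point of $\Phi_w(\tilde v)$, where $\tilde v$ is one of the $\mathcal O(t)$ lifts of
elements of $\mathcal V$ based within bounded distance of $\mathcal F$. Thus $\gamma_1^{-1}\gamma_2$ lies in a set of at most $Ct$ elements which depends only on $\mathcal C$.

Apply this with $s=C_1,\,C_1+w,\,C_1+2w,\dots$ We see that $\gamma$ is a product of at most $2t/w$ elements of that set and two end factors.
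The end factors move $\mathcal F$ by at most $C+w$, so they can be chosen in $t^{\mathcal O(1)}$ ways. The total number of choices is at most
$t^{\mathcal O(1)}(Ct)^{2t/w}\leq t^{\mathcal O(1)}e^{\varepsilon t/2}$.
\end{proof}

The same bound holds for the number of closed geodesics of length $\leq2t$ which lie in the $t^{-B}$-neighborhood of $\mathcal C$: take $x=y$ on the axis.

\section{Reducing to small random perturbations}
\label{s:reduction}

\subsection{The two estimates}

For the rest of the paper we put
\begin{equation}
\label{e:parameters}
h:=2^{-n},\qquad \eta:=\tfrac1{100},\qquad \tau:=h^{1-10\eta},\qquad t:=L\log(1/h),
\end{equation}
where $L\geq1$ is a fixed integer and $n\to\infty$.

Fix $\rho_0\in C^\infty(\mathbb R)$ equal to 1 on $(-\infty,0]$ and to 0 on $[1,\infty)$. For $g\in\mathcal G$ and $\lambda\in\mathbb C$, define
\begin{align*}
\widetilde R_g(\lambda)&:=\int_0^\infty\rho_0(s-t)e^{i\lambda s}E(s)\,ds,\\
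\mathcal B_g(\lambda)&:=\int_0^\infty(\rho_0''+2i\lambda\rho_0')(s-t)e^{i\lambda(s-t)}E(s)\,ds .
\end{align*}
Since $E''=-P_gE$, $E(0)=0$, and $E'(0)=I$, two integrations by parts give
\begin{equation}
\label{e:identity}
\widetilde R_g(\lambda)(P_g-\lambda^2)=I-e^{i\lambda t}\mathcal B_g(\lambda).
\end{equation}

Next, for each integer $q\geq1$ fix $\rho_1\in\CIc((0,q+2);[0,1])$ equal to 1 on $[1,q+1]$, and define for $\mu>0$
$$
T_g(\mu):=\ztr\int\rho_1(s-t)e^{i\mu s}\cos(s\sqrt{P_g})\,ds .
$$
Here $\ztr$ is the Hadamard finite part of the integral over the diagonal. By finite propagation speed and~\eqref{e:displacement},
the kernel $k(x,x)$ of this operator equals a constant $k_0$, its value on $\mathbb H^d$, at distance more than $Ct$ from $\K_1$. Hence
\begin{equation}
\label{e:zero-trace}
T_g(\mu)=\int_M(k(x,x)-k_0)\,d\vol+k_0\cdot\operatorname{0-vol}(M,g),
\end{equation}
where $\operatorname{0-vol}$ is the finite part of the volume.

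Now fix $g\in\mathcal G$ and a smooth real function $\varphi$ supported in $\K_1$. Let $V$ be a random function distributed as $\varphi_\omega$ in~\eqref{e:random}, and put
\begin{equation}
\label{e:psi}
\psi:=(\sqrt{1-\tau^2}-1)\varphi+\tau V .
\end{equation}
In both of the following statements, $h$ is small enough depending on all the other data, including $g$ and $\varphi$.

\begin{proposition}[Upper bound]
\label{p:upper}
Let $0<\beta<\frac12\gcl(g)$ and $L(\gcl(g)-2\beta)>d+3$. With probability at least $1-h$ we have $g^\psi\in\mathcal G$ and
\begin{equation}
\label{e:upper}
\|\indic_{\K_3}\mathcal B_{g^\psi}(\lambda)\indic_{\K_3}\|_{L^2\to L^2}\leq e^{-\beta t}
\quad\text{when }h^{-1}\leq\Re\lambda\leq2h^{-1},\ |\Im\lambda|\leq\beta+1.
\end{equation}
\end{proposition}

\begin{proposition}[Lower bound]
\label{p:lower}
Let $\beta>\frac12\gcl(g)$, $0<\varepsilon<\eta$, and let $q$ be large enough for~\eqref{e:pressure} to hold.
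With probability at least $1-h^{\varepsilon/2}$ we have $g^\psi\in\mathcal G$ and
\begin{equation}
\label{e:lower}
\big|\{\mu\in[h^{-1+\eta},h^{-1-\varepsilon}]\colon|T_{g^\psi}(\mu)|\geq e^{-\beta t}\}\big|\geq h^{-1+2\varepsilon}.
\end{equation}
\end{proposition}

\subsection{From small perturbations to almost every metric}

The propositions claim no uniformity in $g$. The following lemma makes uniformity unnecessary.
For a bounded measurable function $F(\omega)$, put
$$
\mathbf M_nF(\omega):=\E_{\omega'}F(\sqrt{1-\tau^2}\,\omega+\tau\omega'),
$$
where $\omega'$ is an independent copy of $\omega$ and $\tau$ is given by~\eqref{e:parameters}.

\begin{lemma}
\label{l:differentiate}
Let $Q_n$ be measurable sets. For almost every $\omega$, if $\mathbf M_n\indic_{Q_n}(\omega)\leq n^{-2}$ for all large $n$, then $\omega\notin Q_n$ for all large $n$.
\end{lemma}
\begin{proof}
Let $U_k$ be the set of $\omega$ such that $\mathbf M_n\indic_{Q_n}(\omega)\leq n^{-2}$ for all $n\geq k$.
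Since $\mathbf M_n$ is self-adjoint,
$$
\sum_{n\geq k}\E\big(\indic_{Q_n}\mathbf M_n\indic_{U_k}\big)=\sum_{n\geq k}\E\big(\indic_{U_k}\mathbf M_n\indic_{Q_n}\big)<\infty .
$$
Thus $\indic_{Q_n}\mathbf M_n\indic_{U_k}\to0$ almost surely. On the other hand, $\mathbf M_n$ is the Ornstein--Uhlenbeck semigroup at time
$-\frac12\log(1-\tau^2)\to0$. Stein's maximal theorem for symmetric diffusion semigroups~\cite[Chapter~III]{Stein} states that
such a semigroup, applied to an $L^2$ function, converges to that function almost everywhere as the time goes to~0.
Hence $\mathbf M_n\indic_{U_k}\to1$ almost everywhere on $U_k$, and so $\indic_{Q_n}\to0$ almost everywhere on $U_k$. Take the union over $k$.
\end{proof}

\subsection{Two facts from scattering theory}

Fix $g\in\mathcal G$. Let $\Gamma_+\subset S^*M$ be the set of points whose backward trajectories are bounded.
The first fact is the outgoing property given by Vasy's method~\cite{Vasy}; see~\cite[\S5.7]{DZw} and~\cite[\S4]{DZa}.

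\begin{proposition}
\label{p:outgoing}
Let $\Re\lambda\to\infty$ with $\Im\lambda$ bounded. Let $u$ be either a resonant state at $\lambda$, in which case put $f:=0$, or
$u=R_g(\lambda)f$ with $f\in L^2$ supported in a fixed compact set. Then for each $\chi\in\CIc(M)$,
\begin{equation}
\label{e:out1}
\|\chi u\|\leq C\|u\|_{L^2(\K_1)}+C|\lambda|^C\|f\|.
\end{equation}
If $\mathcal A$ is a compactly supported pseudodifferential operator of order~0 with semiclassical parameter $1/\Re\lambda$, whose wavefront set does not meet $\Gamma_+$, then
\begin{equation}
\label{e:out2}
\|\mathcal Au\|\leq C|\lambda|^C\|f\|+\mathcal O(|\lambda|^{-\infty})\|u\|_{L^2(\K_1)}.
\end{equation}
\end{proposition}

The second fact is the Poisson formula for compactly supported perturbations of convex co-compact hyperbolic metrics, due to
Guillop\'e--Zworski~\cite{GZ99} for $d=2$ and to Borthwick~\cite{Borthwick} in general.

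\begin{proposition}
\label{p:poisson}
As distributions in $s>0$,
$$
\ztr\cos(s\sqrt{P_g})=\tfrac12\sum_je^{-i\lambda_js}+w(s).
$$
Here $w$ is smooth and bounded with all its derivatives for $s\geq1$. The $\lambda_j$ are the resonances, repeated with multiplicity, together with some points of the imaginary axis.
They satisfy $\#\{j\colon|\lambda_j|\leq\Lambda\}=\mathcal O(\Lambda^d)$ as $\Lambda\to\infty$.
\end{proposition}

Recall also that the resonances are symmetric under $\lambda\mapsto-\bar\lambda$, and that only finitely many $\lambda_j$ have positive imaginary part.

\subsection{Proof of the reduction}

\begin{proof}[Proof of Theorem~\ref{t:main}]
1. If $g=g_\omega$, $\varphi=\varphi_\omega$, and $V=\varphi_{\omega'}$, then $g^\psi$ is the metric~\eqref{e:random} with parameter
$\sqrt{1-\tau^2}\,\omega+\tau\omega'$. Fix rational $\beta,\varepsilon$ and integers $L,q$. Let $Q_n$ be the set of $\omega$ such that $g_\omega\in\mathcal G$ and~\eqref{e:upper}
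fails with $g_\omega$ in place of $g^\psi$. If $g_\omega$ satisfies the hypotheses of Proposition~\ref{p:upper}, then $\mathbf M_n\indic_{Q_n}(\omega)\leq2^{-n}$ for large $n$,
and Lemma~\ref{l:differentiate} applies. The same argument works for~\eqref{e:lower}.

There are countably many choices of the parameters. We conclude that for almost every $\omega$ with $g:=g_\omega\in\mathcal G$,
the estimates~\eqref{e:upper} and~\eqref{e:lower} hold \emph{for the metric $g$ itself}, for all large $n$, and for all such parameters allowed by the two propositions.
Fix this $g$ for the rest of the proof.

\noindent 2. We prove part~(1). Take a rational $\beta\in(0,\frac12\gcl)$, a large $L$, and $\varepsilon>0$.
It suffices to treat the region $\Re\lambda\gg1$, $-\beta+\varepsilon\leq\Im\lambda\leq1$.
If the claim fails there, then by~\eqref{e:out1} there is a sequence of $\lambda,u,f$ as in Proposition~\ref{p:outgoing} with
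$$
\|u\|_{L^2(\K_1)}=1,\qquad\|f\|=\mathcal O(|\lambda|^{-\infty}).
$$
Choose $n$ so that $h^{-1}\leq\Re\lambda\leq2h^{-1}$. Take $\chi_1\in\CIc(\{r<3\})$ equal to 1 on $\K_2$, and put $v:=[P_g,\chi_1]u$. By~\eqref{e:identity},
\begin{equation}
\label{e:three}
\chi_1u=\widetilde R_g(\lambda)\chi_1f+\widetilde R_g(\lambda)v+e^{i\lambda t}\mathcal B_g(\lambda)\chi_1u .
\end{equation}
We estimate each term in $L^2(\K_1)$. The first one is $\mathcal O(h^\infty)$, since $\|\widetilde R_g(\lambda)\|\leq Ce^{Ct}$ is polynomially bounded in $h^{-1}$.
The third one is $\mathcal O(e^{-\varepsilon t})$ by~\eqref{e:upper} and~\eqref{e:out1}.

For the second term, note that $v$ is supported in $\{2\leq r\leq3\}$. By convexity, $r$ has positive derivative along the flow at the points of $\Gamma_+$ over this set.
By~\eqref{e:out1}, \eqref{e:out2}, and elliptic estimates, $\|v\|=\mathcal O(h^{-1})$ and $v=\mathcal Av+\mathcal O(h^\infty)$, where
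$\mathcal A$ is compactly microlocalized in $\{r>\frac32,\ \dot r>c\}$ for some $c>0$.

Since $\supp v$ is separated from $\K_1$, we may cut off the integral defining $\widetilde R_g(\lambda)$ near $s=0$.
We then apply Lemma~\ref{l:kernel} with $\psi=0$ and $\mu=\Re\lambda$, absorbing $e^{-s\Im\lambda}$ into $\rho$ at the cost of a fixed power of $h$.
Up to an arbitrarily high power of $h$, the value of $\widetilde R_g(\lambda)v$ at $x\in\K_1$ is a sum of polynomially many terms
$$
h^{-C}\int e^{i\mu D(\gamma x,y)}a(y)\,\mathcal Av(y)\,dy,
$$
where the derivatives of $a$ and $D$ are bounded by powers of $t$. The vector $-\nabla_yD$ is the initial velocity of a geodesic from $y$ to a point of $\K_1$,
so by convexity it satisfies $\dot r<0$. It is therefore separated from the wavefront set of $\mathcal A$, and each term is $\mathcal O(h^\infty)$ by nonstationary phase.

Thus the right-hand side of~\eqref{e:three} tends to 0 in $L^2(\K_1)$, while the left-hand side has norm~1. This contradiction proves part~(1).

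\noindent 3. We prove part~(2). Take rational numbers $\varepsilon\in(0,\eta)$ and $\beta\in(\frac12\gcl,\frac12\gcl+\varepsilon)$, an integer $L>(2d+1)/\varepsilon$, and a large $q$.
By Proposition~\ref{p:poisson}, for $\mu\in[h^{-1+\eta},h^{-1-\varepsilon}]$ and each $N$,
$$
|T_g(\mu)|\leq C_N\sum_je^{t\Im\lambda_j}(1+|\lambda_j-\mu|)^{-N}+\mathcal O(h^\infty).
$$
The terms with $|\Re\lambda_j-\mu|>\mu^\varepsilon$ contribute $\mathcal O(h^\infty)$.
The terms with $\Im\lambda_j\leq-\beta-\varepsilon$ contribute at most $C\mu^de^{-(\beta+\varepsilon)t}\leq Che^{-\beta t}$.
So for each $\mu$ in the set~\eqref{e:lower}, there is a resonance with $|\Re\lambda-\mu|\leq\mu^\varepsilon\leq h^{-2\varepsilon}$ and $\Im\lambda>-\beta-\varepsilon$.

It follows that for all large $n$ there are at least $\frac12h^{-1+4\varepsilon}$ resonances with $0<\Re\lambda\leq2h^{-1-\varepsilon}$ and
$\Im\lambda>-\frac12\gcl-2\varepsilon$. By part~(1), all but a bounded number of them satisfy $\Im\lambda<-\frac12\gcl+\varepsilon$.
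Since $\varepsilon$ is arbitrarily small, we get part~(2). The two parts together give~\eqref{e:JN}.
\end{proof}

\section{Square root cancellation}
\label{s:random}

We now prove Propositions~\ref{p:upper} and~\ref{p:lower}. The metric $g$, the function $\varphi$, and the number $L$ are fixed, $\psi$ is given by~\eqref{e:psi},
and all geodesics are those of $g$. Note that $e^{Ct}$ is a fixed power of $h^{-1}$, while $t^C$ and $e^{o(t)}$ are $h^{-o(1)}$. The frequency $\mu$ will lie in
$$
I_h:=[h^{-1+\eta},h^{-1-\eta}],\qquad\text{so that}\quad \mu\tau\geq h^{-9\eta},\quad\mu\tau^2\leq h^{0.79}.
$$
For a geodesic segment or closed geodesic $\alpha$, define the centered Gaussian variable
$$
\theta_\alpha:=\int_\alpha V\,ds .
$$
We write $\|X\|_2$ for the $L^2$ norm of a random variable.

\subsection{Gaussian estimates}

By a \emph{polynomial} we mean a continuous polynomial function of $V\in C^m$, where $m$ and the degree are bounded independently of $h$.
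A polynomial $p$ is \emph{small} if $|p|\leq h^{\frac12}(1+\|V\|_{C^m})^C$. By Fernique's theorem, all moments of a small polynomial satisfy
$(\E|p|^k)^{1/k}=\mathcal O(h^{\frac12})$, and the event
$$
\Omega_h:=\{\|V\|_{C^m}\leq t\}
$$
has probability $1-\mathcal O(h^\infty)$. We take $m$ large enough for all the steps below. On $\Omega_h$ we have $g^\psi\in\mathcal G$ for small $h$.

\begin{lemma}
\label{l:hermite}
If $X$ is a real continuous linear functional of $V$ and $p$ is a polynomial of degree at most $k$, then
$|\E(e^{iX}p)|\leq C_ke^{-\frac14\Var X}\|p\|_2$.
\end{lemma}
\begin{proof}
Assume that $s:=\|X\|_2>0$. We have $e^{iX}=e^{-s^2/2}\sum_j(is)^jH_j(X/s)/j!$, where $H_j$ are the Hermite polynomials.
The variable $H_j(X/s)$ has norm $\sqrt{j!}$ and is orthogonal to all polynomials of degree less than $j$. So only the terms $j\leq k$ contribute.
\end{proof}

The next lemma shows that the phases of different geodesics decorrelate unless their images in $M$ nearly coincide. It is the only place where the lower bound in~\eqref{e:cj} is used.

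\begin{lemma}
\label{l:separate}
Fix $B\geq2$ and let $h$ be small. Let $\alpha_1,\dots,\alpha_k$, $k\leq4$, be geodesic segments in $\K_3$ with lengths in $[1,2t]$, and let
$a_i$ be real numbers with $h^{2\eta}\leq|a_i|\leq1$. Assume that
$$
\Big\|\sum_ia_i\theta_{\alpha_i}\Big\|_2\leq h^{3\eta}.
$$
Then each point of $\alpha_i\cap\K_{r_0}$ is within distance $t^{-B}$ of some $\alpha_j$ with $a_ia_j<0$.
\end{lemma}
\begin{proof}
Suppose that this fails at $x_0\in\alpha_i\cap\K_{r_0}$, where we may assume that $a_i>0$. Let $\mathfrak m$ be the signed measure on $\widehat M$
equal to $\vartheta$ times the sum of $a_j$ times arclength on $\alpha_j$. Then
$$
\mathbf v:=\Var\sum_ja_j\theta_{\alpha_j}=\sum_lc_l^2\langle\mathfrak m,e_l\rangle^2 .
$$
Put $s:=t^{-3B}$ and let $H_s>0$ be the heat kernel of $\widehat M$. The function $\vartheta$ is bounded below near $x_0$. By the Gaussian upper and lower bounds for $H_s$,
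$$
\langle\mathfrak m,H_s(x_0,\bullet)\rangle\geq ch^{2\eta}s^{\frac{1-d}2}-Cts^{-\frac d2}e^{-ct^B}\geq\tfrac c2h^{2\eta}.
$$
Here the first term comes from the part of $\alpha_i$ within distance $\sqrt s$ of $x_0$, and the second one from the segments with $a_j<0$.
On the other hand, expanding $H_s$ in eigenfunctions and using Cauchy--Schwarz,
$$
\langle\mathfrak m,H_s(x_0,\bullet)\rangle^2\leq\mathbf v\,H_s(x_0,x_0)\sup_l\big(c_l^{-2}e^{-s\nu_l^2}\big)\leq C\mathbf v\,s^{-\frac d2}e^{C\sqrt t},
$$
where the last inequality follows from~\eqref{e:cj} with $a:=\frac1{6B}$. Thus $\mathbf v\geq h^{4\eta+o(1)}$, contradicting $\mathbf v\leq h^{6\eta}$.
\end{proof}

We call two geodesics \emph{partners}, and write $\alpha\sim\alpha'$, if $\|\theta_\alpha-\theta_{\alpha'}\|_2\leq h^{5\eta}$.
The families we use below are the segments $[y,\gamma x]$, $\gamma\in\Gamma$, for fixed $x,y\in\mathcal F$, and the closed geodesics, in both cases with lengths in $[t,2t]$.
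Lemmas~\ref{l:separate} and~\ref{l:count} show that in either family
\begin{equation}
\label{e:partners}
\text{each geodesic has at most }h^{-o(1)}\text{ partners,}
\end{equation}
uniformly over all the choices.

\subsection{Expanding the perturbed kernel}

\begin{lemma}
\label{l:expand}
Fix $N$. Let $\mu\in I_h$, and let $\rho$ be supported in $[t,t+C]$ and have bounded derivatives. On $\Omega_h$, the kernel of $G^\psi_\rho(\mu)$ on $\Mt$,
with respect to the volume of $g$, is supported in $\{D\leq2t\}$ and equals
\begin{equation}
\label{e:expand}
\mu^{\frac{d-3}2}e^{i\mu(D+\tau\theta_{[y,x]})}J^{-\frac12}\big(a_d\,\rho(D)+p(x,y)\big)+\mathcal O(h^N).
\end{equation}
Here $p$ and its derivatives in $x,y$ up to any fixed order are small polynomials, which vanish unless $D\in\supp\rho$.
\end{lemma}
\begin{proof}
We apply Lemma~\ref{l:kernel} with so many terms that the remainder is $\mathcal O(h^N)$, which is possible because $C_0$ does not depend on the number of terms.
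Changing the volume form multiplies the kernel by $e^{d\cdot\psi(y)}$.
By tameness and~\eqref{e:variation}, on $\Omega_h$ we have
$$
\mu(D^\psi-D-\tau\theta_{[y,x]})=\mathcal O(\mu\tau^2t^C),\qquad
|\log(J^\psi/J)|+|b_j(\psi)-b_j(0)|+|\psi|=\mathcal O(\tau t^C).
$$
All of these are $\mathcal O(h^{3/4})$. Replace $D^\psi$, $\log J^\psi$, $b_j$ by their Taylor polynomials at $\psi=0$, and then replace the exponentials of the above small quantities by their
Taylor polynomials. If the orders are high enough, the total error is $\mathcal O(h^N)$.

Apart from $a_d\rho(D)$, every resulting term is a polynomial in $V$ with tame coefficients, which contains at least one of the factors $\mu\tau^2$, $\tau$, $\mu^{-1}$
and a derivative of $\rho$, possibly of order~0, evaluated at $D$. These terms make up $p$.
\end{proof}

\subsection{The upper bound}

\begin{proof}[Proof of Proposition~\ref{p:upper}]
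Let $\lambda$ lie in the rectangle $\frac12h^{-1}\leq\Re\lambda\leq3h^{-1}$, $|\Im\lambda|\leq\beta+2$, and put $\mu:=\Re\lambda$.
Then $\mathcal B_{g^\psi}(\lambda)=\mu e^{-i\mu t}G^\psi_\rho(\mu)$, where $\rho$ is supported in $[t,t+1]$ and has bounded derivatives.
By Lemma~\ref{l:expand}, on $\Omega_h$ the kernel of this operator at $x,y\in\mathcal F$ equals $\mu^{\frac{d-1}2}e^{-i\mu t}S(x,y)$ up to an arbitrarily high power of $h$, where
$$
S(x,y):=\sum_{\gamma\colon t\leq D_\gamma\leq t+1}e^{i\mu(D_\gamma+\tau\theta_\gamma)}J_\gamma^{-\frac12}a_\gamma .
$$
Here $D_\gamma,\theta_\gamma,J_\gamma$ refer to the segment $[y,\gamma x]$, and the $a_\gamma$ are polynomials with bounded moments. By Lemma~\ref{l:hermite} and Schur's bound,
$$
\E|S(x,y)|^2\leq C\Big(\max_\gamma\sum_{\gamma'}e^{-\frac14\mu^2\tau^2\Var(\theta_\gamma-\theta_{\gamma'})}\Big)\sum_\gamma J_\gamma^{-1}.
$$
In the sum over $\gamma'$, the partners of $\gamma$ contribute at most $h^{-o(1)}$ by~\eqref{e:partners}. Each of the other $\mathcal O(e^{Ct})$ terms is at most $\exp(-\frac14h^{-8\eta})$.
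Next, by~\eqref{e:polar}, the convexity of $\K_3$, and~\eqref{e:escape},
$$
\int_{\mathcal F\times\mathcal F}\sum_\gamma J_\gamma^{-1}\,dx\,dy
=\int_t^{t+1}\vol\{v\in SM\colon v,\Phi_s(v)\text{ lie over }\K_3\}\,ds=e^{-\gcl t+o(t)}.
$$
We obtain the following bound on the Hilbert--Schmidt norm:
$$
\E\big(\indic_{\Omega_h}\|\indic_{\K_3}\mathcal B_{g^\psi}(\lambda)\indic_{\K_3}\|_{\mathrm{HS}}^2\big)\leq h^{-d}e^{-\gcl t}.
$$
The operator is holomorphic in $\lambda$. So the supremum of its squared norm over the smaller rectangle in~\eqref{e:upper} is bounded by a constant times the integral
over the larger one, which has area $\mathcal O(h^{-1})$. By Markov's inequality, with probability $1-\mathcal O(h^2)$ this supremum is at most
$h^{-d-3}e^{-\gcl t}\leq e^{-2\beta t}$.
\end{proof}

\subsection{The lower bound}
\label{s:lower}

We first write the trace as a sum over the closed geodesics $\alpha$ with $t\leq\ell_\alpha\leq t+q+2$. All sums over $\alpha$ below have this range.

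\begin{lemma}
\label{l:trace}
Fix $N$. On $\Omega_h$ we have for all $\mu\in I_h$
$$
T_{g^\psi}(\mu)=a_d'\,S(\mu)+\mathcal O(h^N),\qquad
S(\mu):=\sum_\alpha e^{i\mu(\ell_\alpha+\tau\theta_\alpha)}\big(A_\alpha+m_\alpha p_\alpha(\mu)\big).
$$
Here $a_d'\neq0$ is a constant and the $p_\alpha(\mu)$ are small polynomials. The numbers $A_\alpha$ do not depend on $\mu,V$ and satisfy
$0\leq A_\alpha\leq t^Cm_\alpha$. If $t+1\leq\ell_\alpha\leq t+q+1$, then $A_\alpha\geq t^{-C}m_\alpha$.
\end{lemma}
\begin{proof}
1. Since $\cos(s\sqrt P)=E'(s)$, the operator in the definition of $T$ is $-i\mu G_\rho(\mu)$ with $\rho(s)=(\rho_1-i\mu^{-1}\rho_1')(s-t)$.
We use~\eqref{e:zero-trace} and Lemma~\ref{l:expand}. The integration is over a set of volume $\mathcal O(e^{Ct})$ and there are $\mathcal O(e^{Ct})$ elements of $\Gamma$ involved.
So the remainder in~\eqref{e:expand} is negligible, and so are the term $\gamma=1$ and the constant $k_0$, for which $D=0\notin\supp\rho$.
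Grouping the other terms by conjugacy classes, we are left with a constant multiple of
$$
\sum_{[\gamma]\neq1}\mu^{\frac{d-1}2}\int_{\Gamma_\gamma\backslash\Mt}e^{i\mu f_\gamma(x)}\,a_\gamma(x)\,d\vol(x),\qquad
a_\gamma:=e^{i\mu\tau\theta_{[x,\gamma x]}}J^{-\frac12}\big(\rho_1(f_\gamma-t)+p\big).
$$
Here $\Gamma_\gamma$ is the centralizer of $\gamma$, which is infinite cyclic, and $p$ is a small polynomial together with its derivatives.

\noindent 2. On the support of $a_\gamma$, the derivatives of $f_\gamma$ are $\mathcal O(t^C)$. On $\Omega_h$, the derivatives of $a_\gamma$ of order $k$ are $\mathcal O(t^C(\mu\tau)^k)$.
The constants in stationary and nonstationary phase depend polynomially on these bounds.
At distance at least $\frac12$ from the axis, $|\nabla f_\gamma|\geq c$ by~\eqref{e:displacement}. Each integration by parts gains a factor of $\tau$, up to powers of $t$, so this region contributes $\mathcal O(h^N)$.

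Near the axis we use Fermi coordinates $(s,\zeta)\in[0,\ell_\alpha^\#)\times\mathbb R^{d-1}$, where $\ell^\#_\alpha$ is the primitive length. For each $s$,
\eqref{e:displacement} shows that $\zeta=0$ is the only critical point of $f_\gamma$, with Hessian $c\leq\partial_\zeta^2f_\gamma\leq t^C$.
We apply stationary phase in $\zeta$ \cite[Theorem~7.7.5]{H1}. Each order of the expansion costs two derivatives of $a_\gamma$ and gains $\mu^{-1}$, for a net gain of $\mu\tau^2$.
So finitely many terms give the error $\mathcal O(h^N)$.

On the axis we have $f_\gamma=\ell_\alpha$ and $\theta_{[x,\gamma x]}=\theta_\alpha$. The leading term is a universal constant times $e^{i\mu(\ell_\alpha+\tau\theta_\alpha)}A_\alpha$, where
$$
A_\alpha:=\rho_1(\ell_\alpha-t)\int_0^{\ell_\alpha^\#}\big(J\det\partial_\zeta^2f_\gamma\big)^{-\frac12}\big|_{\zeta=0}\,ds .
$$
The bounds on $A_\alpha$ follow from~\eqref{e:J-m}. By~\eqref{e:J-m} and the tameness of $\log J$, each of the other terms is $e^{i\mu(\ell_\alpha+\tau\theta_\alpha)}m_\alpha$ times a small polynomial.
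All the terms vanish unless $\ell_\alpha-t\in\supp\rho_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:lower}]
Put
$$
\Sigma:=\sum_\alpha A_\alpha^2,\qquad d\mathbf w(\mu):=he^{-h^2\mu^2/2}\,d\mu\quad\text{on }(0,\infty).
$$
The measure $\mathbf w$ has total mass $\sqrt{\pi/2}\in(1.2,1.3)$. By~\eqref{e:pressure} and Lemma~\ref{l:trace},
\begin{equation}
\label{e:Sigma}
\Sigma=e^{-\gcl t+o(t)},\qquad\sum_\alpha m_\alpha^2\leq h^{-o(1)}\Sigma .
\end{equation}
We expand the square and write $\int_{I_h}|S|^2\,d\mathbf w=Z_1+Z_2$, where $Z_1$ is the contribution of the pairs $\alpha\sim\alpha'$ and $Z_2$ is the contribution of the other pairs.
Both are real.

\noindent 1. We bound $Z_1$ from below by positivity. By~\eqref{e:partners} and~\eqref{e:Sigma} we have $\sum_{\alpha\sim\alpha'}m_\alpha m_{\alpha'}\leq h^{-o(1)}\Sigma$.
On $\Omega_h$, dropping the polynomials $p_\alpha$ therefore changes $Z_1$ by at most $h^{\frac12-o(1)}\Sigma$. After that, extending the integral from $I_h$ to $(0,\infty)$ changes it by at most $h^{\eta-o(1)}\Sigma$.
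With $\ell'_\alpha:=\ell_\alpha+\tau\theta_\alpha$, the resulting expression is
$$
\sum_{\alpha\sim\alpha'}A_\alpha A_{\alpha'}\int_0^\infty\cos\big(\mu(\ell'_\alpha-\ell'_{\alpha'})\big)\,d\mathbf w
=\sqrt{\frac\pi2}\sum_{\alpha\sim\alpha'}A_\alpha A_{\alpha'}\exp\Big(-\frac{(\ell'_\alpha-\ell'_{\alpha'})^2}{2h^2}\Big).
$$
All the terms are nonnegative. Keeping only those with $\alpha=\alpha'$, we get
\begin{equation}
\label{e:Z1}
Z_1\geq1.2\,\Sigma\quad\text{on }\Omega_h .
\end{equation}

\noindent 2. We next estimate fourth moments. For $\mu,\mu'\in I_h$, the expectation $\E(|S(\mu)|^2|S(\mu')|^2)$ is a sum over quadruples $(\alpha_1,\dots,\alpha_4)$.
By Lemma~\ref{l:hermite}, each term is bounded in absolute value by
\begin{equation}
\label{e:quadruple}
t^Cm_{\alpha_1}m_{\alpha_2}m_{\alpha_3}m_{\alpha_4}e^{-\frac14\tau^2\Var X},\qquad
X:=\mu(\theta_{\alpha_1}-\theta_{\alpha_2})-\mu'(\theta_{\alpha_3}-\theta_{\alpha_4}).
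\end{equation}
The terms with $\tau\|X\|_2>h^{-\eta}$ sum to $\mathcal O(h^\infty)$. Call a quadruple \emph{linked} if
\begin{equation}
\label{e:linked}
\tau\|X\|_2\leq h^{-\eta}
\end{equation}
for some $\mu,\mu'\in I_h$. In this case Lemma~\ref{l:separate} applies to $h^{1+\eta}X$, whose norm is at most $h^{10\eta}$. It shows that each of the sets
$\alpha_1\cup\alpha_4$, $\alpha_2\cup\alpha_3$ lies in the $t^{-B}$-neighborhood of the other one, for any fixed $B$. By Lemma~\ref{l:count}, each of the two pairs determines the other one up to $h^{-o(1)}$ choices.
Schur's bound and~\eqref{e:Sigma} now give
\begin{equation}
\label{e:linked-sum}
\sum_{\text{linked}}m_{\alpha_1}m_{\alpha_2}m_{\alpha_3}m_{\alpha_4}\leq h^{-o(1)}\Sigma^2 .
\end{equation}
Taking $\mu=\mu'$, we obtain
\begin{equation}
\label{e:fourth}
\E\int_{I_h}|S|^4\,d\mathbf w\leq h^{-o(1)}\Sigma^2 .
\end{equation}

\noindent 3. The expectation $\E Z_2^2$ is bounded by the integral of~\eqref{e:quadruple} in $d\mathbf w(\mu)\,d\mathbf w(\mu')$, summed over the quadruples with $\alpha_1\not\sim\alpha_2$.
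Fix such a quadruple and $\mu'$. Since $\|\theta_{\alpha_1}-\theta_{\alpha_2}\|_2>h^{5\eta}$, the triangle inequality shows that the set of $\mu$ satisfying~\eqref{e:linked} has diameter at most
$2h^{-6\eta}\tau^{-1}=2h^{-1+4\eta}$. Its $\mathbf w$-measure is thus at most $2h^{4\eta}$. Together with~\eqref{e:linked-sum} this gives
\begin{equation}
\label{e:Z2}
\E Z_2^2\leq h^{4\eta-o(1)}\Sigma^2 .
\end{equation}

\noindent 4. By~\eqref{e:Z1}, \eqref{e:fourth}, \eqref{e:Z2}, and Markov's inequality, with probability at least $1-h^{\varepsilon/2}$ the event $\Omega_h$ holds and
$$
\int_{I_h}|S|^2\,d\mathbf w\geq\Sigma,\qquad\int_{I_h}|S|^4\,d\mathbf w\leq h^{-\varepsilon}\Sigma^2 .
$$
Let $\mathcal E:=\{\mu\in I_h\colon|S(\mu)|^2\geq\frac12\Sigma\}$. Then $\int_{\mathcal E}|S|^2\,d\mathbf w\geq\frac13\Sigma$, so $\mathbf w(\mathcal E)\geq\frac19h^\varepsilon$ by Cauchy--Schwarz.
The set $\{\mu>h^{-1-\varepsilon}\}$ has $\mathbf w$-measure $\mathcal O(h^\infty)$, and $d\mathbf w\leq h\,d\mu$. Hence $\mathcal E\cap[h^{-1+\eta},h^{-1-\varepsilon}]$ has Lebesgue measure at least $h^{-1+2\varepsilon}$.
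Finally, since $2\beta>\gcl$, \eqref{e:Sigma} and Lemma~\ref{l:trace} with $N>\beta L$ show that $|T_{g^\psi}(\mu)|\geq e^{-\beta t}$ on $\mathcal E$. This gives~\eqref{e:lower}.
\end{proof}

\end{document}
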